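# Deflation of Arbitrary Eigenvalues without Eigenvectors by Recursive Preconditioning

Claude

*Autonomous unpublished manuscript*

## Abstract

The conjugate gradient method (CG) is the standard solver for large positive definite systems. It is much faster than its condition number bound when outlying eigenvalues are deflated, either explicitly or through its own superlinear convergence. In finite precision, both effects normally cost one stored dense vector per eigenvalue. We show that these vectors are unnecessary, whatever the shape of the spectrum.

Suppose that a polynomial of degree $t$ would halve the error if some $r$ eigenvalues, lying anywhere, were removed. We construct an approximate inverse that is stored in $r^2t^{o(1)}$ bits and solves each system with $t^{1+o(1)}$ matrix-vector products. Suppose instead that the eigenvalues are separated and exact CG gains $s$ bits of accuracy in $k$ steps. Then a set-up of $k^{1+o(1)}$ products lets us solve every later system with $(k/s)^{1+o(1)}$ products, in $(n+k^2)k^{o(1)}$ bits of memory. These bounds hold in finite precision. They suppress factors that are subpolynomial in the dimension $n$ when the condition number, inverse gaps and inverse accuracy are polynomial in $n$.

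## 1. Introduction

Positive definite linear systems arise throughout scientific computing and machine learning, often as a long sequence with one matrix. In this paper we consider

$$Ax=b, \tag{1.1}$$

where $A\in\mathbb R^{n\times n}$ is symmetric positive definite and is accessed through matrix-vector products. In exact arithmetic, $k$ steps of CG reduce the $A$-norm of the error by at least the factor

$$\min_{\deg p\le k,\ p(0)=1}\ \max_i|p(\lambda_i)|, \tag{1.2}$$

where $\lambda_i$ are the eigenvalues of $A$. This bound is attained for some $b$ (Greenbaum, 1979). Deflating $r$ eigenvectors removes $r$ eigenvalues from the maximum.

Both gains are expensive. Deflation stores $r$ dense vectors, and retaining (1.2) in finite precision usually means storing $k$ dense vectors and orthogonalizing against them. We ask whether the same rates can be reached, for every spectrum, without such a basis.

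### 1.1. Related Work

Deflated CG goes back to Nicolaides (1987) and Saad et al. (2000). Recycling methods collect the deflation space during earlier solves (Parks et al., 2006; Stathopoulos & Orginos, 2010). They keep it explicitly, at a cost of $nr$ numbers. In lattice QCD this space is compressed by exploiting the local coherence of the Dirac operator (Lüscher, 2007; Clark et al., 2018), a property that a general matrix lacks.

Randomized preconditioners remove outliers by sketching (Frangella et al., 2023; Dereziński et al., 2025; Dereziński & Sidford, 2025). The closest to our goal is the basis-less deflation of Balabanov et al. (2025), which represents the deflation space through $A$ and a sketching matrix. These methods target the top of the spectrum. Kelner et al. (2022) give low-memory methods for spectra made of several bands, with a logarithmic loss for each band.

In finite precision, Greenbaum (1989) proved that CG satisfies (1.2) with each eigenvalue replaced by a small interval. Musco et al. (2018) single out the validity of (1.2) in finite precision as an important open question. They exhibit matrices of condition number $\kappa$ for which (1.2) gives $\mathrm{polylog}\,\kappa$ steps, while the interval bound at logarithmic precision gives $\Omega(\kappa^{1/5})$.

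Reorthogonalization (Parlett & Scott, 1979; Simon, 1984) is the usual remedy. It needs $nk$ memory and up to $nk^2$ operations. Reusing the CG polynomial for new right-hand sides also runs into instability (Herre et al., 2026). Recently, Kelner (2026) solved polynomially conditioned systems with $m$ nonzeros in $\tilde O(mn)$ bit operations. This matches exact CG when $k\approx n$, but it does not improve when $k\ll n$.

Several of our ingredients are known:

- Implicit block Krylov spaces with sparse starting blocks appear in Eberly et al. (2007) and Peng & Vempala (2021).
- Recursion through fixed linear operators is used by Axelsson & Vassilevski (1989) and Spielman & Teng (2014).
- Chains of regularized systems are used by Dereziński & Sidford (2025).
- Our sketching argument is of the range-finder type (Halko et al., 2011).
- Thinning the roots of a polynomial is a form of the classical discretization of logarithmic potentials (Saff & Totik, 1997).

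### 1.2. Our Contributions

1. We deflate **any** $r$ eigenvalues, whether small, large or interior, using about $r^2$ stored bits instead of $nr$ (Theorem 2). The remaining spectrum is arbitrary, and we compete with its best polynomial without knowing it. To our knowledge, no earlier method has this guarantee.
2. For separated spectra, we attain (1.2) in finite precision with almost linear overhead (Theorem 3). After one set-up, every right-hand side is solved at the averaged superlinear rate of exact CG. Corollary 1 replaces separation by a perturbation condition.
3. The main new tool is Lemma 2. It splits one good polynomial of high degree into a chain of polynomials of low degree, and bounds the number of eigenvalues that each of them misses.

Our method is a different algorithm from CG. It does not decide how the standard CG recurrence behaves in finite precision.

## 2. Preliminaries and Assumptions

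We write $\|\cdot\|$ for the Euclidean and spectral norms, $\|\cdot\|_F$ for the Frobenius norm, and $\|x\|_T^2=x^\top Tx$. Logarithms are in base 2, and eigenvalues are counted with multiplicity. A *sign vector* is uniformly distributed on $\{\pm1\}^n$. A *product* is a multiplication of a vector by $A$. All hidden constants are absolute.

**Assumption 1.** For an integer $L\ge16$ and $\delta=2^{-L}$:

1. $\delta I\preceq A\preceq I$ and $n\le1/\delta$.
2. Given a precision $P$ and a vector $v$ with $O(P)$-bit entries, a product returns $Av$ with error at most $2^{-P}(1+\|v\|)$.

**Remark 1.**

1. Assumption 1 remains true when $\delta$ is decreased, so $\delta$ also serves as the target accuracy.
2. If $A$ has $m$ nonzero entries of $O(L)$ bits, a product costs $m\cdot\mathrm{poly}(P,L)$ bit operations.

**Definition 1.** A *residual polynomial* is a real polynomial $p$ with $p(0)=1$. We say that $A$ is *$(r,t)$-deflatable* if some residual polynomial of degree at most $t$ satisfies $|p|\le1/2$ on $[\lambda-\delta,\lambda+\delta]$ for all but $r$ eigenvalues $\lambda$.

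**Definition 2.** An *implicit inverse* is a bit string that specifies a symmetric matrix $Z$ with $\|Z-A^{-1}\|\le\delta$. It comes with a deterministic routine that uses products to compute $Zb$ within $\delta$ for any $\|b\|\le1$. One call of this routine is a *solve*.

We use three published results.

**Fact 1** (Nelson & Nguyễn, 2013, with distortion $1/2$, rescaled). For $1\le r\le n\le1/\delta$, there is a random matrix $S\in\{0,\pm1\}^{n\times w}$ with $w=rL^{O(1)}$ and $L^{O(1)}$ nonzeros per row. It is specified by a seed of $L^{O(1)}$ bits, from which each row is computed in time $L^{O(1)}$. For any fixed subspace of dimension at most $r$, with probability at least $1-\delta$, every $v$ in the subspace satisfies $\|S^\top v\|\ge\|v\|/2$.

**Fact 2** (Bernstein's inequality). If $\deg p\le t$ and $y\ge0$, then
$$|p(\mathrm iy)|\le\big(y+\sqrt{1+y^2}\big)^t\max_{[-1,1]}|p|\le e^{ty}\max_{[-1,1]}|p|.$$

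**Fact 3** (Minami, 1996; Combes et al., 2009). Let $A$ be symmetric, and let $D$ be diagonal with independent entries uniform on $[0,\eta]$. A fixed interval of length $h$ contains two or more eigenvalues of $A+D$ with probability $O\big((nh/\eta)^2\big)$.

## 3. Proposed Algorithms

The method rests on three ideas.

1. We approach $A^{-1}$ through shifted inverses $(A+\sigma I)^{-1}$ with decreasing $\sigma$. For $\sigma'<\sigma$, let $\tau(x)=\frac{x+\sigma'}{x+\sigma}$. Then
$$\tau(A)=I-(\sigma-\sigma')(A+\sigma I)^{-1},\qquad (A+\sigma'I)^{-1}=\frac{\tau(A)^{-1}-I}{\sigma-\sigma'}. \tag{3.1}$$
So one step of the chain amounts to inverting $\tau(A)$.
2. Each step uses a polynomial of low degree. The eigenvalues that it misses are handled by a coarse correction on a shallow block Krylov space with a sparse starting block. We store only a small matrix for this space, and regenerate its basis when needed.
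3. Every level is a fixed linear operator. The precision needed by the levels therefore adds up instead of multiplying.

We first describe one step. Here $J$ is the number of levels in the chain.

> **Procedure 1: Learning an approximate inverse of $T$**
>
> **Input:** a routine that applies a symmetric matrix $T$, rank $r$, degree $d$, accuracy $\gamma$.
>
> 1. Set $\zeta=(\gamma\delta^{2d})^2$. Draw $S$ as in Fact 1. Let $K=[S,TS,\dots,T^dS]$, which is never formed.
> 2. Compute $K^\top TK$, whose blocks are $S^\top T^{i+j+1}S$, one column of $S$ at a time. Set $X=(K^\top TK+\zeta I)^{-1}$ and let $G=KXK^\top$.
> 3. For $g\in\mathbb R^d$, write $g(y)=\sum_{i=1}^dg_iy^{i-1}$, $f_g(y)=1-yg(y)$ and $E(g)=(I-GT)f_g(T)$. Draw $\ell=160J(d+1)^2$ sign vectors $z_i$, and let $g$ minimize
> $$\frac1\ell\sum_{i=1}^\ell\|E(g)z_i\|^2+\zeta\|g\|^2 .$$
>
> **Output:** the seed of $S$, the matrix $X$ and the vector $g$. They specify $W=\frac12(W_0+W_0^\top)$, where $W_0=g(T)+Gf_g(T)$.

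The shifts are taken from $\Sigma=\{0\}\cup\{2^{-i}:0\le i\le2L\}$. The absolute integer constant $c\ge6$ below is fixed in Appendix C.

> **Algorithm 1: Recursive implicit deflation**
>
> **Input:** number of levels $J$, ratio $R$, ranks $r_0,\dots,r_{J-1}$.
>
> **Parameters:** $q=c(J+1)$, $\gamma=\delta^q$, $d=280qRL^2$, and $e_j=\delta^{c(J+1-j)}$.
>
> 1. Set $\sigma_0=1$ and $Z_0=\frac12\sum_{i=0}^{qL-1}\big(\frac{I-A}2\big)^i$.
> 2. For $j=0,\dots,J-1$, go through all $\sigma'\in\Sigma$ with $\sigma'<\sigma_j$ in increasing order:
>    - Run Procedure 1 on $T=I-(\sigma_j-\sigma')Z_j$ with rank $r_j$. Let $Z'=(W-I)/(\sigma_j-\sigma')$.
>    - Draw $L$ sign vectors $z$. Accept $Z'$ if all of them satisfy $\|z-(A+\sigma'I)Z'z\|\le\delta^3e_{j+1}$.
>
>    Let $(\sigma_{j+1},Z_{j+1})$ be the first accepted pair $(\sigma',Z')$. If there is none, let it be $(\sigma_j,Z_j)$.
>
> **Output:** the data that specify $Z_J$ if $\sigma_J=0$, and failure otherwise.

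**Remark 2.**

1. By Horner's rule, $K$ and $K^\top$ can each be applied with $d$ applications of $T$, however many columns $S$ has. Hence $W$ can be applied with at most $7d$ applications of $T$.
2. The algorithm is given no eigenvalues and no polynomial. Those appear only in the analysis.

## 4. Main Theory

In this section we show that Algorithm 1 succeeds whenever a good polynomial exists. The proofs are in the appendices. We begin with the error of Procedure 1.

**Lemma 1.** *Let $\frac\delta4I\preceq T\preceq I$. Suppose that a residual polynomial $f^*$ of degree at most $d$ has coefficients of $\ell_1$-norm at most $\delta^{-2d}$, and that $|f^*|\le\gamma$ at all but $r$ eigenvalues of $T$. Then, with probability at least $1-\delta-\frac1{20J}$, Procedure 1 in exact arithmetic gives*
$$\|W-T^{-1}\|\le\delta^{-c_0}\gamma,$$
*where $c_0$ is an absolute constant.*

Next we produce such polynomials. The following definition records a polynomial by its roots.

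**Definition 3.** A *certificate* consists of a number $s\ge7L$ and roots $\theta_1,\dots,\theta_k\in[\delta,2]$, where $1\le k\le s/\delta$. Define
$$\Phi(x)=\prod_{i=1}^k\frac{\max\{|x-\theta_i|,\delta\}}{\theta_i},\qquad N(\sigma)=s+\sum_{i=1}^k\frac{\sigma}{\sigma+\theta_i}.$$
An eigenvalue $\lambda$ of $A$ is *exceptional* if $\Phi(\lambda)>2^{-s}$.

The quantity $N(\sigma)-s$ is a smoothed count of the roots below $\sigma$. The next lemma says that passing from $\sigma$ to $\sigma'$ needs degree only about $N(\sigma)/N(\sigma')$, however large $k$ and $\sigma/\sigma'$ are.

**Lemma 2.** *Take Assumption 1 and a certificate. Let $\delta^2\le\sigma\le1$ and $0\le\sigma'\le\sigma/2$. Suppose that $N(\sigma)\le\rho N(\sigma')$ for an integer $\rho\le4/\delta$. Then there is a residual polynomial $f$ of degree at most $140\rho L^2$, with all roots in $[\delta/2,1]$, that has the following property. If an eigenvalue $\lambda$ is larger than $\sigma$ or is not exceptional, then*
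$$|f(y)|\le\delta\qquad\text{for all }y\in[0,1]\text{ with }|y-\tau(\lambda)|\le\delta^6 .$$

The two lemmas give the general guarantee.

**Theorem 1.** *Take Assumption 1. Let $1\le J\le L$, $2\le R\le2/\delta$ and $n\ge r_0\ge\dots\ge r_{J-1}\ge1$ be integers. Suppose that some certificate satisfies the following two conditions.*

1. *$s+k\le sR^J$.*
2. *Whenever $0\le j<J$, $\sigma\in\Sigma$ and $N(\sigma)\le sR^{J-j}$, at most $r_j$ exceptional eigenvalues lie in $[0,\sigma]$.*

*Then Algorithm 1 returns an implicit inverse with probability at least $9/10$. It works with numbers of $R^{O(1)}L^{O(J)}$ bits. Up to a factor $R^{O(1)}L^{O(J)}$, its costs are:*

- *$r_0^2$ bits for the implicit inverse;*
- *$\sum_{j<J}r_jR^j$ products for the set-up, and $R^J$ products for each solve;*
- *$n+r_0^2$ further bit operations per product, and $n+r_0^2$ bits of working memory.*

We now choose $J$ and $R$. For a sufficiently large absolute constant $C$, let
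$$\Gamma(u)=2^{C\sqrt{\log u\,\log L}}\,L^C .$$
Then $\Gamma(u)\le u^\epsilon L^{O(1/\epsilon)}$ for every $\epsilon\in(0,1)$. In particular, $\Gamma(u)=n^{o(1)}$ when $u$ and $1/\delta$ are polynomial in $n$.

**Theorem 2.** *Take Assumption 1, and let $A$ be $(r,t)$-deflatable with $1\le r\le n$ and $2\le t\le1/\delta$. Put $\Gamma=\Gamma(t)$. Given $r$ and $t$, with probability at least $9/10$ we can compute an implicit inverse of $r^2\Gamma$ bits using $rt\Gamma$ products. Each solve takes $t\Gamma$ products.*

*All numbers have at most $\Gamma$ bits. The working memory and the further bit operations per product are both at most $(n+r^2)\Gamma$.*

**Theorem 3.** *Take Assumption 1, and let the eigenvalues of $A$ be pairwise at least $\delta$ apart. Suppose that (1.2) is at most $2^{-s}$ for integers $1\le s\le k\le n$. Put $\Gamma=\Gamma(2k/s)$. Given $k$ and $s$, with probability at least $9/10$ we can compute an implicit inverse of $k^2\Gamma$ bits using $k\Gamma$ products. Each solve takes $(k/s)\Gamma$ products.*

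*All numbers have at most $\Gamma$ bits. The working memory and the further bit operations per product are both at most $(n+k^2)\Gamma$.*

**Corollary 1.** *In Theorem 3, drop the separation. Suppose instead that (1.2) is at most $2^{-s}$ for $A+D$, for every diagonal $D$ with $0\preceq D\preceq\delta^4I$. Then the conclusion holds with probability at least $4/5$, with an implicit inverse of $(n+k^2)\Gamma$ bits.*

**Remark 3.**

1. For a sparse matrix with $m$ nonzeros, Theorem 3 solves (1.1) in $(mk+k^3)\Gamma$ bit operations, including the set-up. When $k\le\sqrt m$, this is the operation count of exact CG up to the factor $\Gamma$.
2. Theorem 3 does not follow from Theorem 2. Deflating the up to $k$ eigenvalues that lie close to roots of the CG polynomial would give a set-up bound of order $k^2$ when $s=1$. We avoid this by using smaller ranks at the more expensive levels.

## 5. Examples

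We illustrate the bounds on two families of spectra. We report no numerical experiments. The factor $\Gamma$ is too large for the algorithm, as stated, to be practical.

### 5.1. Two Bands with Outliers

Suppose that all but $r$ eigenvalues lie in $[\mu,\kappa\mu]\cup[\nu,\kappa\nu]$, where $2\delta\le\mu\le\nu$. The outliers may lie below, between or above the bands.

A Chebyshev residual polynomial of degree $O(\sqrt\kappa)$ is at most $1/2$ in absolute value on the $\delta$-neighborhood of the lower band, and at most $2^{O(\sqrt\kappa L)}$ on $[0,2]$. Multiply it by a Chebyshev residual polynomial of degree $O(\kappa L)$ for the neighborhood of the upper band. This shows that $A$ is $(r,O(\kappa L))$-deflatable.

Up to the factor $\Gamma$, Theorem 2 therefore gives solves with $\kappa$ products from $r^2$ stored bits. Explicit deflation stores $nr$ numbers.

### 5.2. A Sparse System with Superlinear Convergence

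Let $m=O(n)$ and $\delta=n^{-O(1)}$, and let the spectrum be separated. Suppose that it consists of a band of condition number $\sqrt n$, with $\sqrt n$ outliers above the band and $n^{1/4}$ outliers below it.

Place a root at each outlier, and multiply by a Chebyshev residual polynomial of degree $O(\sqrt n\,L)$ for the band. This gives $k=O(\sqrt n\,L)$ and $s=\lceil n^{1/4}\rceil$. The table compares Theorem 3 with the standard cost bounds, up to factors $n^{o(1)}$.

| Method | First solve | Each later solve | Memory |
|---|---|---|---|
| CG with full reorthogonalization | $n^2$ | $n^2$ | $n^{3/2}$ |
| Kelner (2026) | $n^2$ | $n^2$ | not compared |
| Deflated CG, eigenvectors supplied free | $n^{7/4}$ | $n^{7/4}$ | $n^{3/2}$ |
| Theorem 3 | $n^{3/2}$ | $n^{5/4}$ | $n$ |

## 6. Conclusions and Future Work

We have shown that deflation and superlinear convergence do not require a stored basis. A short chain of learned linear operators reproduces both in finite precision, with subpolynomial overhead.

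Several questions remain. (a) Can $\Gamma$ be made polylogarithmic? (b) Can the work of $r^2$ per product be reduced, so that the term $k^3$ in Remark 3 disappears? (c) Does Lemma 2 have an analogue for indefinite or nonsymmetric matrices?

## References

- Axelsson, O. and Vassilevski, P. S. Algebraic multilevel preconditioning methods I. *Numer. Math.*, 1989.
- Balabanov, O., Ju, C., He, K., Jeendgar, A., and Mahoney, M. W. Preconditioning via randomized range deflation (RandRAND). arXiv:2509.19747, 2025.
- Clark, M. A., Jung, C., and Lehner, C. Multi-grid Lanczos. *EPJ Web Conf.*, 2018.
- Combes, J.-M., Germinet, F., and Klein, A. Generalized eigenvalue-counting estimates for the Anderson model. *J. Stat. Phys.*, 2009.
- Dereziński, M., Musco, C., and Yang, J. Faster linear systems and matrix norm approximation via multi-level sketched preconditioning. *SODA*, 2025.
- Dereziński, M. and Sidford, A. Approaching optimality for solving dense linear systems with low-rank structure. arXiv:2507.11724, 2025.
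- Eberly, W., Giesbrecht, M., Giorgi, P., Storjohann, A., and Villard, G. Faster inversion and other black box matrix computations using efficient block projections. *ISSAC*, 2007.
- Frangella, Z., Tropp, J. A., and Udell, M. Randomized Nyström preconditioning. *SIAM J. Matrix Anal. Appl.*, 2023.
- Greenbaum, A. Comparison of splittings used with the conjugate gradient algorithm. *Numer. Math.*, 1979.
- Greenbaum, A. Behavior of slightly perturbed Lanczos and conjugate-gradient recurrences. *Linear Algebra Appl.*, 1989.
- Halko, N., Martinsson, P.-G., and Tropp, J. A. Finding structure with randomness. *SIAM Review*, 2011.
- Herre, N., Morgan, R. B., Saparamadu, I., and Williams, A. The twin conjugate gradient method for multiple right-hand sides. arXiv:2612.00381, 2026.
- Higham, N. J. *Accuracy and Stability of Numerical Algorithms*. SIAM, 2002.
- Kelner, J. A. Solving linear systems in $\tilde O(mn\log\frac\kappa\epsilon)$ bit operations. arXiv:2609.38101, 2026.
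- Kelner, J., Marsden, A., Sharan, V., Sidford, A., Valiant, G., and Yuan, H. Big-step-little-step: Efficient gradient methods for objectives with multiple scales. *COLT*, 2022.
- Lüscher, M. Local coherence and deflation of the low quark modes in lattice QCD. *JHEP*, 2007.
- Meyer, R., Musco, C., and Musco, C. On the unreasonable effectiveness of single vector Krylov methods for low-rank approximation. *SODA*, 2024.
- Minami, N. Local fluctuation of the spectrum of a multidimensional Anderson tight binding model. *Comm. Math. Phys.*, 1996.
- Musco, C., Musco, C., and Sidford, A. Stability of the Lanczos method for matrix function approximation. *SODA*, 2018.
- Nelson, J. and Nguyễn, H. L. OSNAP: Faster numerical linear algebra algorithms via sparser subspace embeddings. *FOCS*, 2013.
- Nicolaides, R. A. Deflation of conjugate gradients with applications to boundary value problems. *SIAM J. Numer. Anal.*, 1987.
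- Parks, M. L., de Sturler, E., Mackey, G., Johnson, D. D., and Maiti, S. Recycling Krylov subspaces for sequences of linear systems. *SIAM J. Sci. Comput.*, 2006.
- Parlett, B. N. and Scott, D. S. The Lanczos algorithm with selective orthogonalization. *Math. Comp.*, 1979.
- Peng, R. and Vempala, S. Solving sparse linear systems faster than matrix multiplication. *SODA*, 2021.
- Saad, Y., Yeung, M., Erhel, J., and Guyomarc'h, F. A deflated version of the conjugate gradient algorithm. *SIAM J. Sci. Comput.*, 2000.
- Saff, E. B. and Totik, V. *Logarithmic Potentials with External Fields*. Springer, 1997.
- Simon, H. D. The Lanczos algorithm with partial reorthogonalization. *Math. Comp.*, 1984.
- Spielman, D. A. and Teng, S.-H. Nearly linear time algorithms for preconditioning and solving symmetric, diagonally dominant linear systems. *SIAM J. Matrix Anal. Appl.*, 2014.
- Stathopoulos, A. and Orginos, K. Computing and deflating eigenvalues while solving multiple right-hand side linear systems with an application to quantum chromodynamics. *SIAM J. Sci. Comput.*, 2010.

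## A. Proof of Lemma 1

Put $B=\delta^{-2d}$, so that $\zeta B^2=\gamma^2$. Write $f^*=f_{g^*}$. Then $\|g^*\|\le B$.

**The coarse correction.** For any vector $e$, we have $GTe=K\hat\beta$, where $\hat\beta$ minimizes $\|e-K\beta\|_T^2+\zeta\|\beta\|^2$. Since $\frac\delta4I\preceq T\preceq I$, it follows that
$$\|(I-GT)e\|^2\le\frac4\delta\big(\|e-K\beta\|^2+\zeta\|\beta\|^2\big)\qquad\text{for every }\beta. \tag{A.1}$$

Let the columns of $U$ be orthonormal eigenvectors for the at most $r$ eigenvalues of $T$ at which $|f^*|>\gamma$. By Fact 1, with probability at least $1-\delta$, all singular values of $S^\top U$ are at least $1/2$.

On this event, for any unit vector $v$ there is an $\alpha$ with $U^\top S\alpha=U^\top v$ and $\|\alpha\|\le2$. The vector $v-S\alpha$ is orthogonal to the columns of $U$, so
$$\|f^*(T)v-f^*(T)S\alpha\|\le\gamma(1+2\|S\|).$$
Moreover, $f^*(T)S\alpha=K\beta$, where the blocks of $\beta$ are the coefficients of $f^*$ times $\alpha$. Thus $\|\beta\|\le2B$. Applying (A.1) to $e=f^*(T)v$ gives
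$$\|E(g^*)\|^2\le\frac{4\gamma^2}\delta\big((1+2\|S\|)^2+4\big).$$
Since $n\le1/\delta$ and $\|S\|^2\le nL^{O(1)}$, we obtain $\|E(g^*)\|_F\le\delta^{-O(1)}\gamma$.

**The polynomial.** Condition on $S$. Every $E(g)$ lies in the span of the matrices $(I-GT)T^i$ for $0\le i\le d$. Let $Q_1,Q_2,\dots$ be a basis of this span that is orthonormal for the Frobenius inner product.

For a sign vector $z$, the variable $z^\top Q_i^\top Q_jz$ has mean $\mathbf 1_{i=j}$ and variance at most $2\|Q_i^\top Q_j\|_F^2\le2$. By Markov's inequality, the empirical Gram matrix of this basis is within $1/2$ of the identity in Frobenius norm, except with probability $8(d+1)^2/\ell=1/(20J)$. On this event, every $Q$ in the span satisfies
$$\tfrac12\|Q\|_F^2\le\frac1\ell\sum_i\|Qz_i\|^2\le\tfrac32\|Q\|_F^2 .$$
Comparing the minimizer $g$ with $g^*$ gives
$$\tfrac12\|E(g)\|_F^2\le\tfrac32\|E(g^*)\|_F^2+\gamma^2 .$$

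Finally, $I-W_0T=E(g)$, so $\|W_0-T^{-1}\|\le\frac4\delta\|E(g)\|\le\delta^{-c_0}\gamma$. Because $T^{-1}$ is symmetric, the same bound holds for $W$. ∎

## B. Proof of Lemma 2

For $\theta\in[\delta,2]$ we have $\delta/2\le\tau(\theta)<1$. Direct calculation gives
$$1-\tau(x)=\frac{\sigma-\sigma'}{x+\sigma},\qquad 1-\frac{\tau(x)}{\tau(\theta)}=(1-\tau(x))\,\frac{\theta-x}{\theta+\sigma'}. \tag{B.1}$$

**Construction.** Call a root *low* if it is at most $3\sigma$, and *high* otherwise. Each low root contributes at least $1/4$ to $N(\sigma)$, so there are at most $4N(\sigma)$ low roots.

Let $a=\lfloor N(\sigma')/(7L)\rfloor$. Since $N(\sigma')\ge s\ge7L$, we have $a\ge1$ and $a\ge N(\sigma')/(14L)$. Hence
$$N(\sigma')/a\ge7L,\qquad N(\sigma)/a\le14\rho L. \tag{B.2}$$
Sort the low roots, with multiplicity, and keep those in positions $a,2a,3a,\dots$. At most $56\rho L$ roots are kept. Define
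$$f(y)=(1-y)^{130\rho L^2}\prod_{\theta\text{ kept}}\Big(1-\frac y{\tau(\theta)}\Big).$$
This is a residual polynomial with the required degree and roots. Fix an eigenvalue $\lambda$ and a point $y\in[0,1]$ with $|y-\tau(\lambda)|\le\delta^6$.

**Case 1: $\lambda>\sigma$.** By (B.1), $1-y\le\frac12+\delta^6\le2^{-1/2}$. Each factor for a kept root is at most $2/\delta$ in absolute value. Since $56(L+1)\le60L$,
$$|f(y)|\le2^{-65\rho L^2+56\rho L(L+1)}\le2^{-5\rho L^2}\le\delta .$$

**Case 2: $\lambda\le\sigma$, and $\lambda$ is not exceptional.** Define
$$\phi(\theta)=\frac{\max\{|\theta-\lambda|,\delta\}}{\theta+\sigma'} .$$
Using $\frac\theta{\theta+\sigma'}\le\exp\big(-\frac{\sigma'}{\sigma'+\theta}\big)$, we get
$$\prod_{i=1}^k\phi(\theta_i)=\Phi(\lambda)\prod_{i=1}^k\frac{\theta_i}{\theta_i+\sigma'}\le2^{-N(\sigma')}. \tag{B.3}$$

We first remove the high roots. For a high root $\theta$, we have $\phi(\theta)\ge1-u$, where $u=\frac{\lambda+\sigma'}{\theta+\sigma'}\le\frac12$. Also,
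$$u\le\tau(\lambda)\frac{2\sigma}\theta\le\frac83\,\tau(\lambda)\frac\sigma{\sigma+\theta}.$$
Since $1-u\ge e^{-2u}$ on $[0,\frac12]$,
$$\prod_{\theta\text{ high}}\phi(\theta)\ge e^{-6\tau(\lambda)N(\sigma)}\ge(1-\tau(\lambda))^{6N(\sigma)} .$$
Together with (B.3), this gives
$$(1-\tau(\lambda))^{6N(\sigma)}\prod_{\theta\text{ low}}\phi(\theta)\le2^{-N(\sigma')}. \tag{B.4}$$

We next thin the low roots. Let $h=\log\phi$ on $[\delta,2]$. The logarithm of the numerator of $\phi$ takes values in $[-L,1]$ and is monotone on each side of $\lambda$. The logarithm of the denominator is monotone, with values in $[-L,2]$. Hence $h$ has total variation at most $3L+4$, and $|h|\le L+2$.

Split the sorted low roots into consecutive blocks of length $a$. The value of $h$ at the last root of a block differs from the block average by at most the variation of $h$ across that block. Fewer than $a$ roots are left over. Therefore
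$$\sum_{\theta\text{ kept}}h(\theta)\le\frac1a\sum_{\theta\text{ low}}h(\theta)+(3L+4)+(L+2)\le\frac1a\sum_{\theta\text{ low}}h(\theta)+5L .$$
Take the $a$-th root of (B.4) and use (B.2). Since $6N(\sigma)/a\le84\rho L\le130\rho L^2$, we obtain
$$(1-\tau(\lambda))^{130\rho L^2}\prod_{\theta\text{ kept}}\phi(\theta)\le\delta^{-5}2^{-7L}=\delta^2. \tag{B.5}$$

It remains to pass from $\tau(\lambda)$ to $y$. We have $1-\tau(\lambda)\ge1/4$ and $\phi(\theta)\ge\delta/3$. By (B.1),
$$1-y\le(1-\tau(\lambda))(1+24\delta^4),\qquad\Big|1-\frac y{\tau(\theta)}\Big|\le\phi(\theta)+2\delta^5\le\phi(\theta)(1+24\delta^4).$$
The degree of $f$ is at most $140\rho L^2\le560\delta^{-2}$, so the accumulated factor is at most $\exp(13440\,\delta^2)\le2$. By (B.5), $|f(y)|\le2\delta^2\le\delta$. ∎

## C. Proof of Theorem 1

Throughout, $Z_j$ denotes the exact symmetric matrix specified by the stored data. We maintain the invariant
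$$\|Z_j-(A+\sigma_jI)^{-1}\|\le e_j. \tag{C.1}$$
It holds for $j=0$, because $\|(I-A)/2\|\le1/2$ and $e_0=2^{-qL}$. Steps 1–3 treat Procedure 1 and the tests as exact. Step 4 accounts for rounding.

**Step 1: one candidate.** Assume (C.1), and write $\sigma=\sigma_j$. Let $\sigma'\in\Sigma$ with $\sigma'<\sigma$, so that $\sigma'\le\sigma/2$ and $\sigma-\sigma'\ge\delta^2/2$.

By (3.1), $\|T-\tau(A)\|\le e_j\le\delta^6$. The eigenvalues of $\tau(A)$ lie in $[\delta/2,\,1-\delta^2/4]$. Hence
$$\tfrac\delta4I\preceq T\preceq I,\qquad\|T^{-1}-\tau(A)^{-1}\|\le8\delta^{-2}e_j .$$
If $\|W-T^{-1}\|\le2\delta^{-c_0}\gamma$, then (3.1) and $\gamma\le e_j$ give
$$\|Z'-(A+\sigma'I)^{-1}\|\le2\delta^{-2}\big(8\delta^{-2}+2\delta^{-c_0}\big)e_j\le\delta^{-c_1}e_j$$
for an absolute integer $c_1\ge1$. We fix $c=c_1+5$. The last bound then equals $\delta^5e_{j+1}$, and we call a candidate that satisfies it *accurate*.

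**Step 2: the test.** Let $F=I-(A+\sigma'I)Z'$. An accurate candidate is always accepted, because every sign vector satisfies
$$\|Fz\|\le2\sqrt n\,\delta^5e_{j+1}\le\delta^4e_{j+1}.$$

Now suppose that $\|Z'-(A+\sigma'I)^{-1}\|>e_{j+1}$. Then $\|F\|>\delta e_{j+1}$. A top right singular vector $v$ of $F$ has an entry of magnitude at least $n^{-1/2}$. By flipping the sign of $z$ in that coordinate, we see that $|v^\top z|\ge n^{-1/2}$ with probability at least $1/2$. In that case $\|Fz\|\ge\delta^{3/2}e_{j+1}$. So such a candidate is accepted with probability at most $2^{-L}=\delta$. If no such candidate is accepted, (C.1) is preserved.

**Step 3: progress.** Let $\sigma_j^*$ be the largest $\sigma\in\Sigma$ with $N(\sigma)\le sR^{J-j}$. Condition 1 gives $\sigma_0^*=1$. Since $N$ is strictly increasing with $N(0)=s$, we have $\sigma_J^*=0$. We show by induction that $\sigma_j\le\sigma_j^*$.

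If $\sigma_j\le\sigma_{j+1}^*$, there is nothing to prove. Otherwise, consider the candidate $\sigma'=\sigma_{j+1}^*$, and let $\sigma^+$ be the next larger element of $\Sigma$. We have $N(\sigma^+)\le2N(\sigma')$:

- If $\sigma'>0$, this holds because $\sigma^+=2\sigma'$.
- If $\sigma'=0$, it holds because $N(\delta^2)\le s+k\delta\le2s$.

By maximality, $N(\sigma^+)>sR^{J-j-1}$. Therefore
$$N(\sigma_j)\le sR^{J-j}\le2R\,N(\sigma').$$

Apply Lemma 2 with $\rho=2R$, and set $f^*=f^q$. Its degree is at most $d$, and its coefficients have $\ell_1$-norm at most $(1+2/\delta)^d\le\delta^{-2d}$. By Weyl's inequality, the ordered eigenvalues of $T$ are within $\delta^6$ of those of $\tau(A)$. By Condition 2, $|f^*|\le\delta^q=\gamma$ at all but $r_j$ of them.

The randomness in Procedure 1 is independent of $T$. By Lemma 1 and Step 1, this candidate is accurate, except with probability $\delta+1/(20J)$. Then it is accepted unless a smaller shift was accepted first. In both cases $\sigma_{j+1}\le\sigma_{j+1}^*$.

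There are at most $J(2L+1)$ candidates. The total failure probability is thus at most
$$\tfrac1{20}+J(2L+2)\delta<\tfrac1{10}.$$
On success, $\sigma_J=0$ and $\|Z_J-A^{-1}\|\le\delta^c\le\delta$.

**Step 4: rounding.** We use fixed-point numbers with $P$ fractional bits and $O(P)$ bits in total, and report failure on overflow.

Under (C.1), every candidate satisfies $\|T\|\le1$ and $\|X\|\le1/\zeta$. Comparing the objective for $g$ with its value at $0$, and using (A.1), gives $\zeta\|g\|^2\le4n/\delta$. Hence there is an $H=O(dL)$ such that $2^H$ bounds all the dimensions and each of
$$\ell,\quad\|S\|,\quad\|X\|,\quad\|g\|,\quad1/\zeta,\quad1/\gamma,\quad1/(\sigma_j-\sigma').$$

Suppose that the routine for $Z_j$ has error at most $\xi_j(1+\|v\|)$ on input $v$, where $\xi_j\ge2^{-P}$. We may take $\xi_0=2^{O(H)-P}$.

Consider the evaluation of $Z'v$. Every exact intermediate vector is a linear function of $v$. A perturbation of an intermediate vector also propagates linearly to later ones. Each of these linear maps is a sum of $\mathrm{poly}(d)$ products, and each product consists of powers of $T$ and $O(1)$ other factors of norm at most $2^H$. All these maps therefore have norm $2^{O(H)}$.

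By induction over the steps, as long as $2^{O(H)}\xi_j\le1$, the computed vectors have norm at most $2^{O(H)}(1+\|v\|)$, and we may take $\xi_{j+1}=2^{O(H)}\xi_j$. The constants do not depend on $j$, so
$$\xi_j\le2^{O((j+1)H)-P}.$$

The same argument shows that $K^\top TK$ and the normal equations for $g$ are computed with error $2^{O(H)}\xi_j$. Both regularized matrices have smallest eigenvalue at least $\zeta$. We solve these systems by Cholesky factorization in $O(P)$-bit arithmetic, which is backward stable (Higham, 2002, Chapter 10), and we symmetrize $X$. The stored $X$ and $g$, and the matrix $W$ that they specify, then differ from their exact values by $2^{O(H)}\xi_j$.

Take $P$ to be a sufficiently large constant multiple of $(J+1)H$. Then $W$ changes by at most $\gamma$, which Step 1 allows. The test residuals change by at most $\delta^4e_{j+1}$, which the margins in Step 2 allow. The final routine has error at most $\delta$.

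**Step 5: cost.** We have $d=O(RL^3)$ and $P=O(RL^5)$. By Remark 2, one application of $Z_j$ takes at most
$$(7d)^jqL\le R^jL^{O(J)}$$
products. Outside its recursive calls, one application of a level takes $(n+r_0^2)\,\mathrm{poly}(d)$ bit operations. Taking $j=J$ gives the cost of a solve.

At level $j$ there are $O(L)$ candidates. Each takes $r_j\,\mathrm{poly}(d)$ applications of $Z_j$ and $(nr_j+r_j^3)\,\mathrm{poly}(d)$ other bit operations. Summing over $j$ gives the cost of the set-up.

Each level stores two shifts, a seed, $X$ and $g$, which together take $r_j^2\,\mathrm{poly}(d)$ bits. The columns of $S$ and the sign vectors are processed one at a time. Thus each of the $J$ levels of the recursion holds only $O(d)$ vectors of length $n$, besides its small matrices. ∎

## D. Proof of Theorems 2 and 3

Both proofs use two preliminary observations.

**Moving the roots.** Write a residual polynomial of degree at most $t$ as $\prod_{i=1}^t(1-\omega_ix)$, where $\omega_i\in\mathbb C$ may be zero. Let $0<x_0<x_1$, and replace each $\omega_i$ by its projection onto the segment $[1/x_1,1/x_0]$. Since $|1-\omega x|=x\,|1/x-\omega|$, this does not increase $|p|$ anywhere on $[x_0,x_1]$. So we may assume that $p$ has exactly $t$ roots, all in $[x_0,x_1]$.

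**Choosing the levels.** For a certificate, put $u=1+k/s$. In both applications, $2\le u\le2/\delta$. Choose
$$J=\Big\lceil\sqrt{\log u/\log L}\,\Big\rceil,\qquad R=\lceil u^{1/J}\rceil .$$
Then $J\le L$, $2\le R\le2/\delta$ and $u\le R^J\le2^Ju$. Hence Condition 1 of Theorem 1 holds, and
$$R^{O(1)}L^{O(J)}=2^{O(\sqrt{\log u\,\log L})}L^{O(1)}.$$

**Proof of Theorem 2.** We apply Theorem 1 with $L'=3L$ and $\delta'=\delta^3$ in place of $L$ and $\delta$. Move the roots of $p$ into $[\delta/2,2]$.

For all but $r$ eigenvalues $\lambda$, we still have $|p|\le1/2$ on $[\lambda-\delta/2,\lambda+\delta/2]$. For these eigenvalues, Fact 2 gives
$$\prod_{i=1}^t\frac{\max\{|\lambda-\theta_i|,\delta'\}}{\theta_i}\le|p(\lambda+\mathrm i\delta')|\le\tfrac12e^{2t\delta'/\delta}\le2^{-1/2}.$$

List each root $14L'$ times and take $s=7L'$. This is a certificate with $k/s=2t\le1/\delta'$, and it has at most $r$ exceptional eigenvalues. Thus Condition 2 holds with $r_j=r$. Since
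$$\sum_{j<J}r_jR^j\le rR^J\le r\,2^J(1+2t),$$
Theorem 1 gives the stated bounds. ∎

**Proof of Theorem 3.** We apply Theorem 1 with $L'=L+1$ and $\delta'=\delta/2$. Take a polynomial $p$ that attains (1.2), and move its roots into $[\delta,1]$.

List each root $a=\lceil7L'/s\rceil$ times, and put $s'=as$. This is a certificate with $ak$ roots and parameter $s'$, where $7L'\le s'\le8L's$ and $ak/s'=k/s\le1/\delta'$.

If an eigenvalue $\lambda$ is at distance at least $\delta'$ from every root, then $\Phi(\lambda)=|p(\lambda)|^a\le2^{-s'}$. So every exceptional eigenvalue is at distance less than $\delta'$ from some root. By separation, distinct eigenvalues need distinct roots.

If $\lambda\le\sigma$, its root is at most $2\sigma$ and contributes at least $1/3$ to $N(\sigma)$. Hence at most $3N(\sigma)$ exceptional eigenvalues lie in $[0,\sigma]$, and Condition 2 holds with
$$r_j=\min\{n,\ 3s'R^{J-j}\}.$$
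Finally,
$$r_0\le\sum_{j<J}r_jR^j\le3Js'R^J\le3J2^Js'(1+k/s)=O(J2^JLk).$$
Theorem 1 gives the stated bounds. ∎

## E. Proof of Corollary 1

We separate the eigenvalues by a random diagonal perturbation, as in Meyer et al. (2024). Draw the diagonal entries of $D$ independently and uniformly from $[0,\delta^4]$.

For $h\in(0,1)$, choose $O(1/h)$ intervals of length $2h$ such that any two points of $[0,2]$ within distance $h$ lie in a common interval. By Fact 3, $A+D$ has an eigenvalue gap below $h$ with probability $O(n^2h\delta^{-8})$. This is at most $1/10$ for a suitable $h=\delta^{O(1)}$.

Round the entries of $D$ down to $O(L)$ bits, changing each by at most $h/4$. The gaps remain at least $h/2$, and the hypothesis of the corollary applies to the rounded matrix. Only these leading bits need to be drawn.

Now apply Theorem 3 to $(A+D)/2$, with $\delta$ replaced by a sufficiently high constant power of $\delta$, and halve the resulting inverse. Since
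$$\|(A+D)^{-1}-A^{-1}\|\le\delta^2,$$
this is an implicit inverse of $A$. Storing $D$ takes $O(nL)$ further bits. ∎
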